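\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{enumitem,cite}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ip}[1]{\langle #1\rangle}
\def\d{\,\mathrm d}
\def\R{\mathbb R}
\def\n{\mathbf n}
\def\t{\mathbf t}
\def\E{\mathcal E}
\def\G{\mathcal G}
\def\N{\mathcal N}
\def\eps{\varepsilon}
\def\la{\lessapprox}
\def\id{\mathrm{id}}
\def\div{\operatorname{div}}

\title{\Large\bf Convergence of an unfitted parametric finite element method for the Stefan problem with surface tension and the Mullins--Sekerka flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

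\begin{abstract}
We prove that the fully discrete, piecewise linear front-tracking method of Barrett, Garcke and N\"urnberg converges to smooth solutions of the two-phase Stefan problem with Gibbs--Thomson law and of the Mullins--Sekerka flow. The result holds in dimensions two and three, with or without kinetic undercooling. When the step size is proportional to the mesh sizes, the interface and its normal converge with order one in the mean square, up to a logarithm. There are two main difficulties: the interface mesh may degenerate, and the exact and computed temperatures have their kinks on different surfaces, neither of which is resolved by the bulk mesh. We bound the accumulated mesh distortion by a sum of squared maximum norms, which is estimated through a discrete Green's function differentiated at its pole. The misplaced kink is handled by discrete maximal $\ell^4$-regularity and an $H^{-1}$ estimate for the enthalpy.
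\end{abstract}

\section{Introduction}

The basic sharp-interface model of solidification is the Stefan problem with surface tension,
\begin{equation}\label{PDE}
\left\{\begin{aligned}
\vartheta\partial_tu-\Delta u&=0&&\text{in }\Omega\setminus\Gamma(t),\\
\partial_\n u_{\rm solid}-\partial_\n u_{\rm liquid}&=v&&\text{on }\Gamma(t),\\
\beta v+H+u&=u_*&&\text{on }\Gamma(t),\\
u&=0&&\text{on }\partial\Omega .
\end{aligned}\right.
\end{equation}
Here $u$ is the temperature and $\Gamma(t)$ is the boundary of the solid, with outer normal $\n$, normal velocity $v$ and mean curvature $H=\div_\Gamma\n$. The constants $u_*\in\R$, $\vartheta\ge0$ and $\beta\ge0$ are the melting temperature, the heat capacity and the coefficient of kinetic undercooling. For $\vartheta=\beta=0$, \eqref{PDE} is the Mullins--Sekerka flow. Smooth local solutions are constructed in \cite{ES97,EPS03}.

Front-tracking finite element methods for such problems have been used in three dimensions since the work of Schmidt \cite{Schmidt96}. In the method of Barrett, Garcke and N\"urnberg (BGN) \cite{BGN10,BGN20}, a polyhedral interface moves through a bulk mesh that is not fitted to it. Each step is one linear system, and the tangential motion of the vertices is determined implicitly. Solvability and stability estimates are known for this method. To our knowledge, its convergence has remained open, even in the plane.

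The closest error analysis is that of Veeser \cite{Veeser99}, for a different, spatially semidiscrete method for planar dendritic growth. Diffuse-interface approximations are analysed in \cite{FP05}, and a bulk--surface model of tumour growth on fitted meshes in \cite{EKL25}. For BGN-type methods without a bulk equation, convergence was proved for stabilized schemes for curves \cite{BL25,BGV25}. Results for the unmodified scheme for curve shortening and mean curvature flow appeared in \cite{Rao26,YLi26a}, and closed surfaces with isoparametric elements of degree at least six are treated in \cite{YLi26b}. Other convergent methods for mean curvature flow can be found in \cite{KLL19,BL24,HLT26}.

In this paper we prove convergence of the BGN method for \eqref{PDE} in $\R^N$, $N=2,3$, for all $\vartheta,\beta\ge0$, on any time interval on which the solution is smooth. Regularity of the interface mesh is assumed only at $t=0$. Let $\rho^j$ be the signed distance to $\Gamma(t_j)$, restricted to the computed interface $\Gamma_h^j$, and let $U^j$ be the computed temperature. For mesh sizes proportional to the step size $\tau$, Theorem \ref{thm} gives
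\[
\Big(\sum_j\tau\|\rho^j\|_{H^1(\Gamma_h^j)}^2+\vartheta\sum_j\tau\|U^j-u(t_j)\|_{L^2(\Omega)}^2\Big)^{1/2}\le C\tau|\log\tau| .
\]
The proof rests on the following techniques.
\begin{itemize}
\item Mesh distortion as a quadratic variation: To estimate stochastic convolutions, Bai, Cui and Li \cite{BCL26} need gradient bounds that are uniform in space and square integrable in time. They differentiate the discrete Green's function at its pole, identify the result as the Galerkin approximation of a Green's function with datum $-\nabla\tilde\delta$, where $\tilde\delta$ is a regularized delta function, and use localized energy estimates. A similar norm governs our problem, because the distortion of the interface mesh accumulates like $\sum_j\|\rho^j\|_{W^{1,\infty}}^2$. We bound this sum by a Green's function estimate (Lemma \ref{lem:green}). Since the scheme is implicit, an elliptic form suffices; on flat domains that form goes back to Rannacher and Scott \cite{RS82}.

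\item Separation of the kink: A displacement of the interface by $\rho$ changes the temperature by about $|\rho|^{1/2}$ in $H^1$, which rules out a direct Gronwall argument. We split off the temperature generated by the exact velocity on the computed interface. Its error is estimated by discrete maximal $\ell^4$-regularity and by a dyadic decomposition in frequency (Lemma \ref{lem:bulk}).

\item Recovery of the normal velocity: For $\beta=0$ the physical dissipation does not control the velocity in $L^2$. The numerical dissipation does, with the loss of a factor $\tau^{-1/4}$. This is enough to keep the mesh regular (Lemma \ref{lem:mesh}).

\item An enthalpy estimate: The lost factor is regained by measuring the error of the enthalpy in $H^{-1}$, as is done for the Stefan problem without surface tension \cite{Elliott87}. Surface tension turns the dissipation in this estimate into $\|\rho\|_{H^1}^2$ (Lemma \ref{lem:core}).
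\end{itemize}
Three further ideas are borrowed. The error is measured by the distance to the exact surface, as in \cite{BL24}. The area is expanded around an extended normal field, as in the relative entropy method \cite{FHLS20,FHLS24}. The vertices are compared with the motion of minimal deformation rate, which Hu and Li \cite{HL22} identified as a formal limit of the BGN method.

Section \ref{sec2} contains the scheme and the theorem. Section \ref{sec3} collects estimates on polyhedral surfaces, Green's function estimates and trace inequalities. The theorem is proved in Section \ref{sec4}.

\section{The main results}\label{sec2}

Let $\Omega\subset\R^N$, $N=2,3$, be a convex polygon or polyhedron, and put $d=N-1$. We consider a solution of \eqref{PDE} on $[0,T]$ with the following regularity.
\begin{enumerate}[label={\bf (A)}]
\item $\Gamma(t)$ is a smooth family of closed embedded hypersurfaces, not necessarily connected, which bound solids compactly contained in $\Omega$. The function $u$ is Lipschitz on $[0,T]\times\Omega$. Within each phase, $\nabla^2u$ and $\nabla\partial_tu$ are bounded in $L^2$ uniformly in $t$.
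\end{enumerate}
Let $s(t,\cdot)$ be the signed distance to $\Gamma(t)$, negative in the solid. It is smooth in a tube $\{|s|\le2r_0\}\subset\Omega$, where we set $\xi=\nabla s$ and $\pi=\id-s\xi$. Define $B$ and $\lambda$ on $\Gamma(t)$ by
\begin{equation}\label{MDR}
B\cdot\n=v,\qquad-\Delta_\Gamma B=\lambda\n .
\end{equation}
This is an elliptic system for the tangential part of $B$. It is coercive because a constant tangential field vanishes, so it has a unique smooth solution; see \cite{HL22}. We extend $B$ and $\lambda$ constantly along normals. Then $\partial_ts+\xi\cdot B=0$ in the tube. The flow map of $B$ is denoted by $X(t):\Gamma(0)\to\Gamma(t)$.

Let $S_k\subset H_0^1(\Omega)$ be the space of continuous piecewise linear functions on a shape-regular, quasi-uniform triangulation of size $k$. We write $(\cdot,\cdot)$ for the $L^2(\Omega)$ product, and $(\cdot,\cdot)_k$ for either this product or its mass-lumped version.

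On a triangulated polyhedral interface $\Gamma_h^j$ with outer normal $\nu$, let $S_h$ be the space of continuous piecewise linear functions, $I_h$ the nodal interpolation and $\nabla_h$ the surface gradient. Put
\[
\ip{f,g}=\int_{\Gamma_h^j}f\cdot g,\qquad a(f,g)=\ip{\nabla_hf,\nabla_hg},\qquad
\ip{f,g}_h=\sum_K\frac{|K|}{N}\sum_{x\text{ vertex of }K}(f\cdot g)|_K(x).
\]
The vertex normal $\omega\in S_h^N$ is given by $\omega(x)=\sum_{K\ni x}|K|\,\nu|_K\big/\sum_{K\ni x}|K|$.

Let $t_j=j\tau$, $M=\lfloor T/\tau\rfloor$ and $d_\tau f^j=(f^{j+1}-f^j)/\tau$. The scheme of \cite{BGN10}, with the coupling integrals evaluated exactly, seeks $U^{j+1}\in S_k$, $V^j\in S_h^N$ and $\kappa^j\in S_h$ such that, with $v_h=I_h(V^j\cdot\omega)$,
\begin{subequations}\label{scheme}
\begin{align}
\vartheta(d_\tau U^j,\varphi)_k+(\nabla U^{j+1},\nabla\varphi)&=\ip{v_h,\varphi}&&\forall\varphi\in S_k,\label{s1}\\
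\ip{\beta v_h+\kappa^j,\psi}_h+\ip{U^{j+1}-u_*,\psi}&=0&&\forall\psi\in S_h,\label{s2}\\
a(\id+\tau V^j,\eta)&=\ip{\kappa^j\nu,\eta}_h&&\forall\eta\in S_h^N.\label{s3}
\end{align}
\end{subequations}
The new interface is $\Gamma_h^{j+1}=(\id+\tau V^j)(\Gamma_h^j)$.

We take for $U^0$ the nodal interpolant of $u(0)$. The surface $\Gamma_h^0$ is shape regular and quasi-uniform of size $h$, its vertices lie on $\Gamma(0)$, and $\pi(0,\cdot):\Gamma_h^0\to\Gamma(0)$ is bijective. We call the inverse map $X_h^0$ and put $X_h^{j+1}=(\id+\tau V^j)\circ X_h^j$.

The following form of discrete maximal regularity will be used. It is the Hilbert space case of \cite[Theorem 3.1]{KLL16}.
\begin{proposition}\label{prop:MR}
Let $A$ be a positive self-adjoint operator on a finite-dimensional Hilbert space. If $x^0=0$ and $d_\tau x^j+Ax^{j+1}=f^j$, then $\sum_{j\le n}\|Ax^{j+1}\|^4\le C\sum_{j\le n}\|f^j\|^4$, with an absolute constant $C$.
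\end{proposition}

\begin{theorem}[Convergence of the front-tracking method]\label{thm}
Let $\vartheta,\beta\ge0$, assume {\rm(A)}, and fix any $c_*\ge1$. There are $\tau_0,C>0$ such that the following holds, with $\ell=|\log\tau|$, whenever
\begin{equation}\label{coupling}
\tau\le\tau_0,\qquad\tau^{c_*}\le h\le c_*\tau,\qquad\tau^{c_*}\le k\le c_*\tau .
\end{equation}
The scheme \eqref{scheme} is uniquely solvable for $0\le j<M$. The surfaces $\Gamma_h^j$ are embedded, their meshes are uniformly shape regular and quasi-uniform, and $\|X_h^j-X(t_j)\|_{W^{1,\infty}(\Gamma(0))}\le\tau^{1/5}$. With
\[
\mathrm{err}_j=\|s(t_j)\|_{L^2(\Gamma_h^j)}+\|\nu-\n\circ\pi(t_j)\|_{L^2(\Gamma_h^j)},
\]
we have
\begin{align}
\sum_{j=1}^M\tau\Big(\mathrm{err}_j^2+\vartheta\|U^j-u(t_j)\|_{L^2(\Omega)}^2\Big)&\le C\ell^2\tau^2,\label{T1}\\
\sum_{j=1}^M\tau\|\nabla(U^j-u(t_j))\|_{L^2(\Omega)}^2&\le C\ell\tau,\label{T2}\\
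\max_{j\le M}\mathrm{err}_j^2+\sum_{j=0}^{M-1}\tau\|\kappa^j-H\circ\pi(t_j)\|_{L^2(\Gamma_h^j)}^2&\le C\ell^4\tau^{3/2}.\label{T3}
\end{align}
The Hausdorff distance between $\Gamma_h^j$ and $\Gamma(t_j)$ is at most $C\ell^{1/2}(\tau+\mathrm{err}_j)$. The constants depend on the data, the exact solution, $c_*$, and the regularity constants of the bulk mesh and of $\Gamma_h^0$.
\end{theorem}

\begin{remark}
Condition \eqref{coupling} includes the balanced choice $h\simeq k\simeq\tau$ with arbitrary ratios. For this choice, \eqref{T1} and \eqref{T2} give, up to the logarithm, the orders of best approximation of a curved normal field by piecewise constants and of a kink on a general unfitted mesh. We do not claim that the order $3/4$ in \eqref{T3} is sharp.
\end{remark}

\begin{remark}
The theorem does not cover anisotropic surface energies, different conductivities in the two phases, or step sizes with $\tau/\max(h,k)\to0$.
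\end{remark}

\section{Preliminaries}\label{sec3}

From now on \eqref{coupling} holds and $\tau_0$ is sufficiently small. The constants $c,C>0$ do not depend on $h$, $k$, $\tau$ or the time level.

\subsection{Function spaces}

We call a polyhedral surface $\Sigma$ \emph{regular at time $t$} if $\Sigma=Y(\Gamma(0))$, where $Y\circ(X_h^0)^{-1}$ is continuous and piecewise affine on $\Gamma_h^0$, and
\[
\|Y-X(t)\|_{W^{1,\infty}(\Gamma(0))}\le c_0 .
\]
Here $c_0$ is a small fixed constant. The mesh of $\Sigma$ is then shape regular and quasi-uniform of size comparable to $h$. The map $\pi\circ Y\circ X(t)^{-1}$ differs from the identity of $\Gamma(t)$ by $O(c_0)$ in $W^{1,\infty}$. It is therefore injective, and it is onto by invariance of domain. Hence $\pi:\Sigma\to\Gamma(t)$ is bi-Lipschitz, and $\Sigma$ is an embedded normal graph with $\nu\cdot\xi>0$.

In this section $\Sigma$ is regular at time $t$, and the notation introduced for $\Gamma_h^j$ refers to $\Sigma$. The norms of $L^2$, $H^1$, $L^\infty$ and $W^{1,p}$ on $\Sigma$ are written $\|\cdot\|$, $\|\cdot\|_1$, $\|\cdot\|_\infty$ and $\|\cdot\|_{1,p}$. Integrals without a domain are over $\Sigma$. The $L^2(\Omega)$ norm is $\|\cdot\|_\Omega$. The norms induced by $\ip{\cdot,\cdot}_h$ and $(\cdot,\cdot)_k$ are $|\cdot|_h$ and $|\cdot|_k$; on the finite element spaces they are equivalent to the $L^2$ norms.

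Let $[f]$ be the piecewise constant function with $[f]|_K=\|f\|_{W^{1,\infty}(K)}$. For $\psi\in S_h$ we have $\|[\psi]\|_{L^p}\le C\|\psi\|_{1,p}$. Put
\begin{equation}\label{defq}
\rho=s(t)|_\Sigma,\qquad q=\tau+[\rho],\qquad\eps=\tau+\|\rho\|_1,\qquad Q=\|q\|_\infty .
\end{equation}
On each element $\rho$ and $\nabla_h\rho$ oscillate by $O(h)$, so $\|q\|\le C\eps$. Since $\xi=(\nu\cdot\xi)\nu+\nabla_h\rho$,
\begin{equation}\label{tilt}
\tfrac12|\nu-\xi|^2=1-\nu\cdot\xi\le|\nabla_h\rho|^2 .
\end{equation}
The metric of $\Sigma$ and the metric pulled back from $\Gamma(t)$ by $\pi$ agree up to a factor $1+O(q)$. Let $\chi(t)$ and $\chi_\Sigma$ be the indicator functions of the solids bounded by $\Gamma(t)$ and $\Sigma$. Integration along normals gives
\begin{equation}\label{sliver}
(\chi_\Sigma-\chi(t),f)=\int_\Sigma\int_0^{\rho(x)}f(x-\sigma\xi(x))\,J\d\sigma\d x,\qquad J=1+O(|\rho|+|\nabla_h\rho|^2).
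\end{equation}

\subsection{Properties of the finite element spaces}

\begin{enumerate}[label={\bf (P\arabic*)}]
\item {\bf Sobolev inequalities.} Since $d\le2$,
\[
\|f\|\le C\|f\|_{1,1},\qquad\|f\|_{L^3}^3\le C\|f\|^2\|f\|_1,\qquad\|f\|_{L^p}\le C\sqrt p\,\|f\|_1\quad(p\ge2).
\]
The inverse inequality with $p=|\log h|$ yields $\|\psi\|_\infty\le C\ell^{1/2}\|\psi\|_1$ for $\psi\in S_h$. Applied to $I_h\rho$, this gives $\|\rho\|_\infty\le C\ell^{1/2}\eps$.

\item {\bf Super-approximation.} If $f$ is smooth in the tube and $\psi\in S_h$, then
\[
|(1-I_h)(f\psi)|+h|\nabla_h(1-I_h)(f\psi)|\le Ch^2[\psi].
\]
Consequently $|\ip{f\nu,\eta}-\ip{f\nu,\eta}_h|\le Ch^2\int[\eta]$ for $\eta\in S_h^N$.

\item {\bf Normal and tangential parts.} Let $\Pi=I-\xi\otimes\xi$ and $\N\psi=I_h(\psi\xi)$. For $\eta\in S_h^N$ put $\eta_\perp=I_h(\xi\cdot\eta)$ and $\eta_\top=I_h(\Pi\eta)$, so that $\eta=\N\eta_\perp+\eta_\top$. We call $\eta$ \emph{tangential} if $\eta_\perp=0$. By (P2),
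\[
[\eta_\perp]+[\eta_\top]\le C[\eta],\qquad[\xi\cdot\eta-\eta_\perp]\le Ch[\eta],\qquad[\N\psi-\psi\xi]\le Ch[\psi].
\]
By \eqref{tilt}, the function $\eta_\omega=I_h(\eta\cdot\omega)$ satisfies $\|\eta_\omega-\eta_\perp\|+\|\eta_\omega-\eta\cdot\nu\|\le C\eps\|\eta\|_\infty$.

\item {\bf Bulk approximation.} For $\varphi,\varphi'\in S_k$ we have $|(\varphi,\varphi')_k-(\varphi,\varphi')|\le Ck\|\varphi\|_\Omega\|\nabla\varphi'\|_\Omega$. If $u_k$ is the nodal interpolant, the Ritz projection $R_ku$ or the $L^2$-projection $P_ku$ of $u=u(t)$, then
\[
\|u-u_k\|_\Omega+k\|\nabla(u-u_k)\|_\Omega\le Ck^{3/2}.
\]
For the interpolant, use the Lipschitz bound on the elements cut by $\Gamma(t)$, whose total volume is $O(k)$, and the $H^2$ bound on the others. The two projections are then handled by duality and by the inverse inequality, respectively.
\end{enumerate}

\subsection{First variation of a polyhedral surface}

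\begin{lemma}\label{lem:var}
For every Lipschitz vector field $\eta$ on $\Sigma$,
\begin{equation}\label{var}
\big|a(\id,\eta)-\ip{(\Delta s)\nu,\eta}-a(\rho,\xi\cdot\eta)\big|\le C\int q^2[\eta].
\end{equation}
For $\eta\in S_h^N$,
\begin{equation}\label{varB}
\big|a(I_hB,\eta)-\ip{\lambda\nu,\eta}_h\big|\le C\int q[\eta].
\end{equation}
If $\eta\in S_h^N$ is tangential and $\psi\in S_h$, then $\|\eta\|\le C\|\nabla_h\eta\|$ and
\begin{equation}\label{cross}
|a(\eta,\N\psi)|\le C\min\big\{\|\eta\|_1\|\psi\|,\ \|\eta\|\|\psi\|_1\big\}+C\int q[\eta][\psi].
\end{equation}
\end{lemma}

\begin{proof}
Write $\nabla_h=(D_1,\dots,D_N)$, $p=\nabla_h\rho$, $\gamma=\nu\cdot\xi$ and $\mathsf A=\nabla^2s$. Stokes' theorem on the closed oriented surface $\Sigma$ gives $\int(\nu_iD_l-\nu_lD_i)f=0$ for Lipschitz $f$. We take $f=\xi_i\eta_l$ and sum over $i$ and $l$:
\[
\int\gamma\div_h\eta=\int(\Delta s)\,\nu\cdot\eta-\nu\cdot\mathsf A\eta+\nu\cdot\partial_p\eta .
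\]
Since $\mathsf A\xi=0$, we have $\mathsf Ap=-\gamma\mathsf A\nu$, and so $a(\rho,\xi\cdot\eta)=\int\xi\cdot\partial_p\eta-\gamma\,\nu\cdot\mathsf A\eta$. As $a(\id,\eta)=\int\div_h\eta$, the expression on the left of \eqref{var} equals
\[
\int(1-\gamma)(\div_h\eta-\nu\cdot\mathsf A\eta)+(\nu-\xi)\cdot\partial_p\eta .
\]
Now \eqref{tilt} proves \eqref{var}. In particular,
\begin{equation}\label{div}
\Big|\int\div_hF\Big|\le C\int q[F]\qquad\text{if }F\cdot\xi=0 .
\end{equation}
Apply \eqref{div} to $F=\sum_i\eta_i\nabla B_i$. By \eqref{MDR}, $\div_h\nabla B_i=-\lambda\nu_i+O(q)$. Thus $a(B,\eta)=\ip{\lambda\nu,\eta}+O(\int q[\eta])$, and (P2) gives \eqref{varB}.

Let $\eta$ be tangential, and put $T_1=\int\psi\sum_i\nabla_h\eta_i\cdot\nabla\xi_i$ and $T_2=\int\nabla_h\psi\cdot\mathsf A\eta$. The product rule gives $a(\eta,\psi\xi)=T_1-T_2+a(\xi\cdot\eta,\psi)$. Hence, by (P3),
\[
a(\eta,\N\psi)=T_1-T_2+O\Big(h\int[\eta][\psi]\Big).
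\]
On the other hand, \eqref{div} with $F=\psi\mathsf A\eta$ gives $|T_1+T_2|\le C\|\eta\|\|\psi\|+C\int q[\eta][\psi]$. Eliminating either $T_1$ or $T_2$ proves \eqref{cross}.

Finally, let $\bar\eta$ be the mean of $\eta$ on each component of $\Sigma$. The normals of a closed hypersurface span $\R^N$, so
$\|\bar\eta\|\le C\|\xi\cdot\bar\eta\|\le C\|\eta-\bar\eta\|+Ch\|\eta\|_1$. The Poincar\'e inequality now yields $\|\eta\|\le C\|\nabla_h\eta\|$.
\end{proof}

\subsection{Green's functions}

\begin{lemma}\label{lem:green}
If $\ell Q$ is sufficiently small, then every $\psi\in S_h$ satisfies
\[
\|\psi\|_{1,\infty}\le C\ell\Big(\|\psi\|+\sup_{0\ne\psi'\in S_h}\frac{|a(\psi,\psi')|}{\|\psi'\|_{1,1}}\Big).
\]
\end{lemma}

\begin{proof}
We identify functions on $\Sigma$ and on $\Gamma=\Gamma(t)$ through $\pi$, and let $\tilde a$ be the inner product of $H^1(\Gamma)$. Fix an element $K_0$, a point $x_0\in K_0$ and a unit vector $\t$ tangent to $K_0$. Choose $\tilde\delta\in C_0^\infty(K_0)$ with integral one and $|\tilde\delta|+h|\nabla_h\tilde\delta|\le Ch^{-d}$. The functional $F(f)=\ip{-\partial_\t\tilde\delta,f}$ satisfies $F(\psi)=\partial_\t\psi|_{K_0}$ on $S_h$, and
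\[
|F(f)|\le Ch^{-1-d/2}\|f\|_{L^2(K_0)},\qquad|F(f)|\le Ch^{-d/p}\|\nabla_hf\|_{L^p}.
\]
Let $\G\in H^1(\Gamma)$ solve $\tilde a(\G,\cdot)=F$. Its Galerkin approximation $\G_h\in S_h$ is the discrete Green's function differentiated at its pole. Since $\pi$ is uniformly smooth on each element, the usual interpolation estimates hold for $H^2(\Gamma)$. Elliptic regularity and duality give
\[
\|\G-\G_h\|\le Ch^2\|\G\|_{H^2(\Gamma)}\le Ch^{1-d/2}.
\]
If $(1-\Delta_\Gamma)\Phi=f$, then $\int_\Gamma\G f=F(\Phi)$. For $d=2$, this is at most $Ch^{-2/p}\sqrt p\,\|f\|$, and $p=|\log h|$ gives $\|\G\|\le C\ell^{1/2}$. For $d=1$, it is at most $C\|f\|_{L^1}$, so $\|\G\|_\infty\le C$. The weight $\sigma=h+|x-x_0|$ has $\int\sigma^{-d}\le C\ell$. In both dimensions we conclude that
\[
G_0:=\|\sigma^{d/2-1}\G_h\|\le C\ell^{1/2}.
\]

Put $G_1=\|\sigma^{d/2}\nabla_h\G_h\|$. Subtracting a constant from $\sigma^d$ on each element and using the inverse inequality, we find
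\[
\|(1-I_h)(\sigma^d\G_h)\|_{H^1(K)}\le C\|\sigma^{d-1}\G_h\|_{L^2(K)}.
\]
Moreover $|F(I_h(\sigma^d\G_h))|\le Ch^{d/2-1}\|\G_h\|_{L^2(K_0)}\le CG_0$. Testing the equation for $\G_h$ with $I_h(\sigma^d\G_h)$ therefore gives $G_1^2\le C(G_0G_1+G_0^2+G_0)$. Hence $G_1\le C\ell^{1/2}$, and $\|\G_h\|_{1,1}\le C\ell$ by the Cauchy--Schwarz inequality. Finally,
\[
\big|\partial_\t\psi|_{K_0}\big|=|\tilde a(\psi,\G_h)|\le|a(\psi,\G_h)|+C\big(Q\|\nabla_h\psi\|_\infty+\|\psi\|\big)\|\G_h\|_{1,1}.
\]
We take the supremum over $K_0$ and $\t$, absorb $C\ell Q\|\nabla_h\psi\|_\infty$, and use $\|\psi\|_\infty\le C\|\psi\|+C\|\nabla_h\psi\|_\infty$.
\end{proof}

\subsection{Traces and dyadic decomposition}

For a piecewise continuous function $f$ on $\Omega$, define
\[
\tn f=\Big\|\sup_{|\sigma|\le r_0}|f(\cdot+\sigma\n)|\Big\|_{L^2(\Gamma(t))}.
\]
At a discontinuity, $|f|$ means the largest of its one-sided values. Then $\|f\|_{L^2(\Sigma)}\le C\tn f$ for every $\Sigma$ that is regular at time $t$. The estimates below are uniform in $t$. Let $\Delta_k:S_k\to S_k$ be given by $(-\Delta_k\varphi,\varphi')=(\nabla\varphi,\nabla\varphi')$.

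\begin{lemma}\label{lem:trace}
For Lipschitz $f$ on $\Omega$ and $\varphi\in S_k$,
\begin{equation}\label{trace}
\tn f^2\le C\|f\|_\Omega\|f\|_{H^1(\Omega)},\qquad\tn{\nabla\varphi}^2\le C\|\nabla\varphi\|_\Omega\|\Delta_k\varphi\|_\Omega .
\end{equation}
Let $f$ be Lipschitz on $\Sigma$, and let $\|\rho\|_\infty\le w\le r_0/2$. Then $f$ has an extension $\Phi\in H_0^1(\Omega)$ that is constant along normals in $\{|s|\le w\}$, and for which $\varphi=P_k\Phi$ satisfies
\begin{equation}\label{ext}
\|\varphi\|_\Omega\le Cw^{1/2}\|f\|,\qquad\|\nabla\varphi\|_\Omega+k^{-1/2}\tn{\Phi-\varphi}\le Cw^{-1/2}\big(\|f\|+w\|f\|_1\big).
\end{equation}
\end{lemma}

\begin{proof}
The first inequality is the one-dimensional Agmon inequality on each normal segment, integrated over $\Gamma(t)$.

For the second, we follow the proof of \cite[Lemma 4.2]{BCL26} and write $\varphi=R_k\Psi$, where $\Psi\in H^2\cap H_0^1$ and $\Delta\Psi=\Delta_k\varphi$. Let $F$ be a Cl\'ement interpolant of $\nabla\Psi$. Then
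\[
\|F\|_{H^1(\Omega)}\le C\|\Delta_k\varphi\|_\Omega,\qquad\|\nabla\varphi-F\|_\Omega\le Ck\|\Delta_k\varphi\|_\Omega\le C\|\nabla\varphi\|_\Omega .
\]
The first inequality gives the required bound for $\tn F$. Each bulk element projects onto a subset of $\Gamma(t)$ of measure $O(k^{d})$. The inverse inequality therefore gives $\tn{\nabla\varphi-F}^2\le Ck^{-1}\|\nabla\varphi-F\|_\Omega^2$, which obeys the same bound.

To obtain $\Phi$, extend $f$ constantly along normals and multiply by a cutoff function of $s/w$ that equals one on $[-1,1]$ and vanishes outside $[-2,2]$. Then \eqref{ext} follows from the $H^1$-stability of $P_k$, the bound $\|\Phi-P_k\Phi\|_\Omega\le Ck\|\nabla\Phi\|_\Omega$, and \eqref{trace}.
\end{proof}

Define $A_k$ on $S_k$ by $(A_k\varphi,\varphi')_k=(\nabla\varphi,\nabla\varphi')$. Its spectrum lies in $[c,Ck^{-2}]$. We write $\varphi=\sum_i\varphi_{(i)}$, where $\varphi_{(i)}$ is the spectral component belonging to $[4^i,4^{i+1})$. The sum has at most $C\ell$ terms, and these are orthogonal for both $(\cdot,\cdot)_k$ and $(\nabla\cdot,\nabla\cdot)$. Since $\|\Delta_k\varphi\|_\Omega\le C|A_k\varphi|_k$, \eqref{trace} gives
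\begin{equation}\label{dyadic}
\begin{gathered}
\|\varphi_{(i)}\|_\Omega+\tn{\varphi_{(i)}}\le C2^{-i/2}\|\nabla\varphi_{(i)}\|_\Omega,\\
\tn{\nabla\varphi_{(i)}}\le C\|\nabla\varphi_{(i)}\|_\Omega^{1/2}\|\Delta_k\varphi_{(i)}\|_\Omega^{1/2}\le C2^{i/2}\|\nabla\varphi_{(i)}\|_\Omega .
\end{gathered}
\end{equation}

\section{Convergence for $\vartheta\ge0$ and $\beta\ge0$}\label{sec4}

Suppose that $\Gamma_h^j$ is regular at time $t_j$ for $j\le m$. We write $\rho^j$, $\eps_j$, $Q_j$ and $\chi_h^j$ for the corresponding quantities in \eqref{defq} and \eqref{sliver}, and put $u^j=u(t_j)$, $\chi^j=\chi(t_j)$ and $Z^j=X_h^j-X(t_j)$. The index $j$ is dropped when it is fixed, and $s,\xi,B,\lambda$ are then taken at $t_j$.

We split the temperature as $U^j=\hat U^j+y^j$, where $\hat U^0=U^0$ and
\begin{equation}\label{hatU}
\vartheta(d_\tau\hat U^j,\varphi)_k+(\nabla\hat U^{j+1},\nabla\varphi)=\ip{I_h(B\cdot\omega),\varphi}\qquad\forall\varphi\in S_k .
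\end{equation}
The errors in velocity and curvature are
\[
W=V-I_hB,\qquad e=\kappa-I_h(\Delta s+\tau\lambda).
\]
With the notation $W_\perp$, $W_\top$, $W_\omega$ of (P3), they satisfy
\begin{subequations}
\begin{align}
\vartheta(d_\tau y^j,\varphi)_k+(\nabla y^{j+1},\nabla\varphi)&=\ip{W_\omega,\varphi},\label{E1}\\
\ip{\beta W_\omega+e,\psi}_h+\ip{U^{j+1}-u^{j+1},\psi}&=O(\eps\|\psi\|),\label{E2}\\
a(\rho,\xi\cdot\eta)+\tau a(W,\eta)&=\ip{e\nu,\eta}_h+O\Big(\int q^2[\eta]\Big).\label{E3}
\end{align}
\end{subequations}
Equation \eqref{E3} follows from \eqref{s3}, \eqref{var}, \eqref{varB} and (P2). For \eqref{E2}, put $f=(\beta v+H)\circ\pi$. The Gibbs--Thomson law and the Lipschitz continuity of $u$ give $u^{j+1}-u_*=-f+O(q)$ on $\Gamma_h^j$. Also $\ip{\beta B\cdot\omega+\Delta s+\tau\lambda,\psi}_h=\ip{f,\psi}+O(\eps\|\psi\|)$. Inserting both into \eqref{s2} gives \eqref{E2}.

We measure the errors by
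\begin{gather*}
\E_n^2=\tau^2+\sum_{j=0}^n\tau\eps_j^2,\qquad g_j=\eps_j+\|\hat U^{j+1}-u^{j+1}\|_{L^2(\Gamma_h^j)},\qquad\Theta_j=\tau^{1/2}+\|\nabla(\hat U^{j+1}-u^{j+1})\|_\Omega,\\
D_j^2=\tau\|W\|_1^2+\beta\|W_\omega\|^2+\vartheta\tau\|d_\tau y^j\|_\Omega^2+\|\nabla y^{j+1}\|_\Omega^2,\\
\mathcal K_n=\max_{j\le n}\big(\eps_j^2+\vartheta|y^j|_k^2\big)+\sum_{j<n}\tau D_j^2 .
\end{gather*}
The induction hypothesis $(\mathrm H_m)$ states that the scheme is uniquely solvable for $j<m$, and that
\begin{equation}\label{IH}
\E_m\le\ell^2\tau,\qquad\mathcal K_m+\sum_{j\le m}\tau Q_j^2\le\ell^{10}\tau^{3/2},\qquad\max_{j\le m}\|Z^j\|_{W^{1,\infty}}\le\tau^{1/5}.
\end{equation}
We write $x\la x'$, or $x=O^*(x')$, if $|x|\le C\ell^Cx'$. Thus $(\mathrm H_m)$ implies, for $j\le m$, that $\Gamma_h^j$ is regular and that
\begin{equation}\label{small}
\eps_j+\|\rho^j\|_\infty\la\tau^{3/4},\qquad Q_j\la\tau^{1/4}.
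\end{equation}
In the next three lemmas, $m<M$ and $(\mathrm H_m)$ is assumed.

\begin{lemma}\label{lem:bulk}
For $n\le m$,
\[
\sum_{j\le n}\tau\Theta_j^4\le C\E_n^2,\qquad\sum_{j\le n}\tau g_j^2\le C\ell^2\E_n^2 .
\]
\end{lemma}

\begin{proof}
Let $\bar u$ be the mean of $u$ over $[t_j,t_{j+1}]$. The weak form of \eqref{PDE} gives
\begin{equation}\label{weak}
\vartheta(d_\tau u^j,\varphi)+(\nabla\bar u,\nabla\varphi)=(d_\tau\chi^j,\varphi)=\frac1\tau\int_{t_j}^{t_{j+1}}\!\!\int_{\Gamma(t)}v\varphi\d t .
\end{equation}
Hence $\theta^j=\hat U^j-P_ku^j$ satisfies $\vartheta(d_\tau\theta^j,\varphi)_k+(\nabla\theta^{j+1},\nabla\varphi)=\mathcal F^j(\varphi)$, where
\begin{align*}
\mathcal F^j(\varphi)={}&\ip{I_h(B\cdot\omega),\varphi}-(d_\tau\chi^j,\varphi)+(\nabla(\bar u-u^{j+1}),\nabla\varphi)\\
&+(\nabla(R_k-P_k)u^{j+1},\nabla\varphi)+\vartheta(P_kd_\tau u^j,\varphi)-\vartheta(P_kd_\tau u^j,\varphi)_k .
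\end{align*}
Let $\mathcal L$ be the union of $\{|s(t_j)|\le C\tau\}$ and the region between $\Gamma_h^j$ and $\Gamma(t_j)$. Integration along normals shows that
\[
\int_{\mathcal L}|f|\le C\min\big\{\eps^{1/2}\|f\|_\Omega,\ \eps\tn f\big\}.
\]
In the first two terms of $\mathcal F^j$ we replace $I_h(B\cdot\omega)$ by $B(t_j)\cdot\nu$ and $v$ by $B(t_j)\cdot\n$, at the cost of $C\eps\|\nabla\varphi\|_\Omega$. By the divergence theorem, what remains is the time average of $(\chi_h^j-\chi(t),\div(B(t_j)\varphi))$, an integral over a subset of $\mathcal L$. By (A), $\nabla(\bar u-u^{j+1})$ is bounded on $\{|s(t_j)|\le C\tau\}$ and is $O(\tau)$ in $L^2$ outside this set. The last three terms are estimated by (P4). Altogether,
\[
|\mathcal F^j(\varphi)|\le C\int_{\mathcal L}|\nabla\varphi|+C\eps\|\nabla\varphi\|_\Omega+C\min\big\{k^{1/2}\|\nabla\varphi\|_\Omega,\ k^{3/2}\|\Delta_k\varphi\|_\Omega\big\}.
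\]
With \eqref{trace}, this yields
\begin{equation}\label{F}
|\mathcal F^j(\varphi)|\le C\eps_j^{1/2}\|\nabla\varphi\|_\Omega,\qquad|\mathcal F^j(\varphi)|\le C\eps_j\|\nabla\varphi\|_\Omega^{1/2}\|\Delta_k\varphi\|_\Omega^{1/2}.
\end{equation}
We reduce to a zero initial value by adding $\vartheta\tau^{-1}(\theta^0,\varphi)_k=O(\tau^{1/2}\|\varphi\|_\Omega)$ to $\mathcal F^0$. This preserves the first bound in \eqref{F} and replaces $\eps_0$ by $\tau^{1/2}$ in the second. The change is harmless because $\tau^2\le\E_n^2$.

For $\vartheta>0$, apply Proposition \ref{prop:MR} to $A_k/\vartheta$ in the norm $|A_k^{-1/2}\cdot|_k$. The first bound in \eqref{F} gives $\sum_{j\le n}\tau\|\nabla\theta^{j+1}\|_\Omega^4\le C\E_n^2$. For $\vartheta=0$ this follows by testing with $\theta^{j+1}$.

Next we test with $\theta^{j+1}_{(i)}$ and sum over $j$. The second bound in \eqref{F} and \eqref{dyadic} give
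\[
\sum_{j\le n}\tau\tn{\theta^{j+1}_{(i)}}^2\le C2^{-i}\sum_{j\le n}\tau\|\nabla\theta^{j+1}_{(i)}\|_\Omega^2\le C\E_n^2 .
\]
There are at most $C\ell$ indices $i$, so $\sum_{j\le n}\tau\tn{\theta^{j+1}}^2\le C\ell^2\E_n^2$. It remains to note that $\|\nabla(u-P_ku)\|_\Omega^2+\tn{u-P_ku}\le Ck$ by (P4) and \eqref{trace}.
\end{proof}

The other two lemmas are the core of the argument. They are proved in Sections \ref{sec:mesh} and \ref{sec:core}.

\begin{lemma}\label{lem:mesh}
The scheme is uniquely solvable for $j=m$, and
\[
\mathcal K_{m+1}+\ell^{-2}\sum_{j\le m+1}\tau Q_j^2+\sum_{j\le m}\tau\|e^j\|^2\le C\ell^2\tau^{-1/2}\E_m^2,\qquad\|Z^{m+1}\|_{W^{1,\infty}}\la\tau^{1/4}.
\]
\end{lemma}

\begin{lemma}\label{lem:core}
We have $\displaystyle\E_{m+1}^2+\vartheta\sum_{j\le m}\tau\|U^{j+1}-u^{j+1}\|_\Omega^2\le C\ell^2\tau^2$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm}]
Since $\rho^0$ vanishes at the vertices, $\eps_0+Q_0+\|Z^0\|_{W^{1,\infty}}\le C\tau$. Hence $(\mathrm H_0)$ holds. If $(\mathrm H_m)$ holds, Lemmas \ref{lem:mesh} and \ref{lem:core} bound the new quantities in \eqref{IH} by $C\ell\tau$, $C\ell^8\tau^{3/2}$ and $O^*(\tau^{1/4})$. The constants do not depend on $m$, so $(\mathrm H_{m+1})$ holds for small $\tau_0$. This proves $(\mathrm H_M)$, and with it the statements on solvability, meshes and flow maps.

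By \eqref{tilt} and $|\nabla_h\rho|\le|\nu-\xi|$, the quantities $\eps_j$ and $\tau+\mathrm{err}_j$ are comparable. Thus Lemma \ref{lem:core} gives \eqref{T1} and $\E_M\le C\ell\tau$, and (P1) bounds the Hausdorff distance. Since $\|\kappa-H\circ\pi\|\le\|e\|+C\eps$, Lemma \ref{lem:mesh} gives \eqref{T3}. Finally $\|\nabla(U^{j+1}-u^{j+1})\|_\Omega\le\Theta_j+D_j$, and $\sum_j\tau\Theta_j^2\le C\E_M$ by Lemma \ref{lem:bulk}. This proves \eqref{T2}.
\end{proof}

\subsection{Proof of Lemma \ref{lem:mesh}}\label{sec:mesh}

Throughout, $0\le j\le m$.

\medskip
\emph{Step I: Solvability, and the tangential and normal equations.}

Let $(U,V,\kappa)$ solve the homogeneous version of \eqref{scheme}. Testing with $(U,v_h,V)$ gives
\[
\vartheta\tau^{-1}|U|_k^2+\|\nabla U\|_\Omega^2+\beta|v_h|_h^2+\tau\|\nabla_hV\|^2=0 .
\]
So $U=0$ and $\beta v_h=0$, hence $\kappa=0$, and $V$ is constant on each component. Choose $\varphi\in S_k$ that interpolates $V\cdot\xi$ near each component. Then \eqref{s1} gives
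\[
0=\ip{v_h,\varphi}=\int_{\Gamma(t_j)}(V\cdot\n)^2+O(Q\|V\|_\infty^2),
\]
and therefore $V=0$. The square system \eqref{scheme} is thus uniquely solvable.

Let $\eta$ be tangential. Then $|a(\rho,\xi\cdot\eta)|\le Ch\int q[\eta]$ and $\ip{e\nu,\eta}_h=\ip{e(\nu-\xi),\eta}_h$. Hence \eqref{E3} gives
\begin{equation}\label{tan}
\tau|a(W,\eta)|\le C\|e\|\min\big\{\eps\|\eta\|_\infty,\ Q\|\eta\|\big\}+C\int q^2[\eta].
\end{equation}
The right-hand side is quadratic in the errors. This is the reason why the mesh stays regular.

Next take $\eta=\N\psi$ in \eqref{E3}. Since $|\xi|=1$, we have $a(W_\perp\xi,\psi\xi)=a(W_\perp,\psi)+\int W_\perp\psi|\nabla_h\xi|^2$. Using (P3), \eqref{tilt} and \eqref{cross}, we find that
\[
\rho_h:=I_h\rho+\tau W_\perp\in S_h
\]
satisfies
\begin{equation}\label{nor}
|a(\rho_h,\psi)-\ip{e,\psi}_h|\le C\big(Q^2\|e\|+\tau\|W\|_1\big)\|\psi\|+C\int\big(\tau+q^2+\tau q[W]\big)[\psi].
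\end{equation}

\medskip
\emph{Step II: The energy estimate.}

Put $S=Q+D+g$. Equation \eqref{E2} with $\psi=e$, together with (P1), (P3) and \eqref{small}, gives
\begin{equation}\label{e}
\|e\|\le C(D+g),\qquad\|W\|_\infty\la\tau^{-1/2}D,\qquad\|W_\omega-W_\perp\|\le C\eps\|W\|_\infty\le D .
\end{equation}
Let $\varphi$ be given by \eqref{ext} with $f=W_\perp$ and $w=\tau^{1/2}$, and put $x=\|W_\perp\|+D$. Then
\[
\|\varphi\|_\Omega+\|\varphi-W_\perp\|\le C\tau^{1/4}x,\qquad\|\nabla\varphi\|_\Omega\le C\tau^{-1/4}x .
\]
By \eqref{E1}, $\ip{W_\omega,\varphi}\le C\tau^{-1/4}Dx$. Consequently $\|W_\perp\|^2\le C\tau^{-1/4}Dx+C\tau^{1/4}x^2$, and so
\begin{equation}\label{Wn}
\|W_\perp\|+\|W_\omega\|\le C\tau^{-1/4}D .
\end{equation}
Now take $\eta=W_\top$ in \eqref{tan}. By Lemma \ref{lem:var} and (P1),
\[
\tau\|W_\top\|_1\le C\big(\ell^{1/2}\eps\|e\|+Q\eps+\tau\|W_\perp\|+\tau Q\|W\|_1\big)\la\tau^{3/4}S .
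\]
Hence
\begin{equation}\label{WL2}
\|W\|\la\tau^{-1/4}S .
\end{equation}

We test \eqref{E1}--\eqref{E3} with $y^{j+1}$, $W_\omega$ and $W$. Since $\ip{e\nu,W}_h=\ip{e,W_\omega}_h$, the coupling terms cancel:
\begin{align*}
&a(\rho,\xi\cdot W)+\tau\|\nabla_hW\|^2+\beta|W_\omega|_h^2+\frac\vartheta2\big(d_\tau|y^j|_k^2+\tau|d_\tau y^j|_k^2\big)+\|\nabla y^{j+1}\|_\Omega^2\\
&\qquad\le Cg\|W_\omega\|+CQ\eps\|W\|_1\le C\tau^{-1/4}gD+O^*(\tau^{1/4}S^2).
\end{align*}
Let $\tilde\rho=\rho+\tau\,\xi\cdot W$. By \eqref{Wn} and (P3),
\begin{align*}
\frac{\|\tilde\rho\|_1^2-\|\rho\|_1^2}{2\tau}&=a(\rho,\xi\cdot W)+\ip{\rho,\xi\cdot W}+\frac\tau2\|\xi\cdot W\|_1^2\\
&\le a(\rho,\xi\cdot W)+C\tau^{-1/4}gD+\frac{3\tau}4\|\nabla_hW\|^2+C\tau\|W\|^2 .
\end{align*}
By \eqref{WL2}, $\tau\|W\|^2\la\tau^{1/2}S^2$. We combine the two inequalities and absorb the small multiples of $D^2$:
\begin{equation}\label{energy}
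\|\tilde\rho\|_1^2+\vartheta|y^{j+1}|_k^2+c\tau D^2\le\|\rho\|_1^2+\vartheta|y^j|_k^2+C\tau^{1/2}g^2+O^*(\tau^{5/4}Q^2).
\end{equation}
For $j=m$, \eqref{IH} and Lemma \ref{lem:bulk} now show that $\tau D_m^2\la\tau^{3/2}$. With $\Lambda_j=S_j^2+\tau^{1/2}S_j$, it follows that
\begin{equation}\label{sums}
\sum_{j\le m}S_j^2\la\tau^{1/2},\qquad S_j\la\tau^{1/4},\qquad\sum_{j\le m}\Lambda_j\la\tau^{1/4}.
\end{equation}

\medskip
\emph{Step III: Maximum-norm estimates.}

Let $L=\tau\|W\|_{1,\infty}$. Lemma \ref{lem:green}, \eqref{nor} and $\|\psi\|\le C\|\psi\|_{1,1}$ give
\begin{equation}\label{rhoh}
\|\rho_h\|_{1,\infty}\le C\ell(D+g)+C\ell Q(Q+L).
\end{equation}
For an arbitrary $\eta\in S_h^N$,
\[
a(W_\top,\eta)=a(W,\eta_\top)-a(\N W_\perp,\eta_\top)+a(W_\top,\N\eta_\perp).
\]
We estimate the first term by \eqref{tan}. For the other two we use \eqref{cross}, placing the $H^1$ norm on $W$. Lemma \ref{lem:green}, applied to each component of $W_\top$, yields
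\[
\tau\|W_\top\|_{1,\infty}\le C\ell\big(\tau\|W\|_1+Q\|e\|+Q^2+QL\big)\la\Lambda+QL .
\]
Moreover $L\le C(\|\rho_h\|_{1,\infty}+Q+\tau\|W_\top\|_{1,\infty})$. The terms $QL$ are absorbed by \eqref{small}, so $L\la S$. Let $\Pi$ act on the values of $W$. By (P3), $|\Pi\nabla_h\N W_\perp|\le C\|W\|_\infty+Ch[W]$. We conclude that
\begin{equation}\label{max}
L\la S,\qquad\tau\|W\|_\infty+\tau\|\Pi\nabla_hW\|_\infty\la\Lambda .
\end{equation}

In particular, the surfaces $(\id+\sigma V)(\Gamma_h^j)$, $0\le\sigma\le\tau$, are regular at both times $t_j$ and $t_{j+1}$. A unit tangent vector $\t$ of $\Gamma_h^j$ has $|\t\cdot\xi|\le Q$, and therefore
\begin{equation}\label{metric}
\big||\t+\tau\partial_\t V|^2-1\big|\le C\big(\tau+\tau\|\Pi\nabla_hW\|_\infty+QL+L^2\big)\le C\tau+O^*(\Lambda).
\end{equation}
This bounds the change of metric in one step.

\medskip
\emph{Step IV: Passing to the next surface.}

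Let $\rho^+(x)=s(t_{j+1},x+\tau V(x))$ be the pullback of $\rho^{j+1}$ to $\Gamma_h^j$, and put $r=\rho^+-\tilde\rho$. We expand $s$ at $(t_j,x)$ and use $\partial_ts+\xi\cdot V=\xi\cdot W+\xi\cdot(I_hB-B)$. This gives
\[
[r]\le C\tau^2(1+\|W\|_\infty)(1+[W]).
\]
Hence $\|[r]\|\le C\tau^2+C\ell\tau D^2$, and by \eqref{sums} and \eqref{max},
\begin{equation}\label{r}
\sum_{j\le m}\|[r]\|\le C\tau,\qquad\|[r]\|\la\tau^{3/2},\qquad\|r\|_{1,\infty}\la\tau^{3/4}S .
\end{equation}
Since $\rho^+-\rho_h=(1-I_h)(\rho+\tau\,\xi\cdot W)+r$, (P2) shows that
\begin{equation}\label{diff}
\|\rho^+-\rho_h\|\la\tau^{3/2},\qquad\|\rho^+-\rho_h\|_1\le C\tau,\qquad\|\rho^+-\rho_h\|_{1,\infty}\le C\tau+O^*(\tau^{3/4}S).
\end{equation}

We have $\|\tilde\rho\|_1\le C(\eps+\tau^{1/2}D)\la\tau^{3/4}$. Thus \eqref{metric} gives
\[
\|\rho^{j+1}\|_{H^1(\Gamma_h^{j+1})}^2\le\|\tilde\rho\|_1^2+O^*\big(\tau\eps^2+\tau^2D^2+\tau^{3/2}\Lambda+\tau^{3/4}\|r\|_1\big).
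\]
The $O^*$ terms here and in \eqref{energy} sum to $O^*(\tau^{7/4})$. Summing \eqref{energy}, and using Lemma \ref{lem:bulk} and $\E_m\ge\tau$, we obtain
\[
\mathcal K_{m+1}\le C\ell^2\tau^{-1/2}\E_m^2 .
\]
The bound for $e$ follows from \eqref{e}. By \eqref{rhoh}, \eqref{max} and \eqref{diff},
\begin{equation}\label{Qnew}
Q_{j+1}\le C\ell(D_j+g_j)+O^*(\tau^{1/4}S_j),
\end{equation}
which gives the bound for $\sum\tau Q_j^2$.

It remains to estimate the flow map. From $V=W+I_hB$ and the smoothness of $B$,
\[
\|Z^{j+1}-Z^j-\tau W\circ X_h^j\|_{W^{1,\infty}}\le C\tau\big(\|Z^j\|_{W^{1,\infty}}+\tau\big).
\]
Let $\Pi^j=\Pi(t_j,X_h^j)$ and $b_j=\|Z^j\|_{L^\infty}+\|\Pi^j\nabla Z^j\|_{L^\infty}$, with derivatives taken along $\Gamma(0)$. We have $\xi(X_h^j)\cdot\nabla X_h^j=\nabla(\rho^j\circ X_h^j)=O(Q_j)$ and $\xi(X_h^j)\cdot\nabla X(t_j)=O(|Z^j|)$. Therefore
\[
\|Z^j\|_{W^{1,\infty}}\le C(b_j+Q_j),\qquad j\le m+1 .
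\]
Also $|\Pi^{j+1}-\Pi^j|\le C\tau(1+\|W\|_\infty)$ and $|\nabla Z^{j+1}|\le C(b_j+Q_j+L)\le C$. With \eqref{max}, these facts give
\[
b_{j+1}\le(1+C\tau)b_j+O^*(\Lambda_j).
\]
By \eqref{sums}, $b_{m+1}\la\tau^{1/4}$. By \eqref{Qnew}, $Q_{m+1}\la\tau^{1/4}$. This completes the proof of Lemma \ref{lem:mesh}. \hfill$\square$

\subsection{Proof of Lemma \ref{lem:core}}\label{sec:core}

All estimates of Section \ref{sec:mesh} are available. In particular, \eqref{small} holds for $j\le m+1$, and $\E_{m+1}\la\tau$. We denote by $\iota_j$ any nonnegative sequence with
\[
\sum_{j\le m}\tau\iota_j^2\le C\tau^2 .
\]
Examples are $C\tau$, $O^*(\tau^{1/4}(\eps_j+\eps_{j+1}))$ and, by \eqref{sums}, $O^*(\tau^{1/2}S_j)$. We fix $n\le m$, and $\sum$ stands for $\sum_{j=0}^n$.

\medskip
\emph{Step I: The enthalpy equation.}

Define $z^j\in S_k$, the discrete potential of the enthalpy error, by
\begin{equation}\label{z}
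(\nabla z^j,\nabla\varphi)=\vartheta\big((U^j,\varphi)_k-(u^j,\varphi)\big)-(\chi_h^j-\chi^j,\varphi)\qquad\forall\varphi\in S_k .
\end{equation}
Then $\|\nabla z^0\|_\Omega\le C\tau$. In step $j$, put $\zeta=U^{j+1}-R_k\bar u$. By (A), (P4) and \eqref{trace},
\begin{equation}\label{ubar}
\|R_k\bar u-u^{j+1}\|_\Omega+\tn{R_k\bar u-u^{j+1}}+\|\nabla(R_k\bar u-u^{j+1})\|_\Omega^2\le C\tau .
\end{equation}
It follows that
\begin{equation}\label{mass}
(U^{j+1},\varphi)_k-(u^{j+1},\varphi)=(\zeta,\varphi)_k+O(\tau\|\varphi\|_\Omega).
\end{equation}
With Lemma \ref{lem:bulk} and \eqref{sums}, it also follows that
\begin{equation}\label{zeta}
\|\zeta\|_{L^2(\Gamma_h^j)}\le CS_j,\qquad\|\nabla\zeta\|_\Omega\le C(D_j+\Theta_j)\la\tau^{1/4},\qquad\sum_{j\le m}\tau\|\nabla\zeta\|_\Omega^4\la\tau^2 .
\end{equation}
By \eqref{s1} and \eqref{weak},
\[
(\nabla d_\tau z^j,\nabla\varphi)+(\nabla\zeta,\nabla\varphi)=\mathcal D^j(\varphi):=\ip{v_h,\varphi}-(d_\tau\chi_h^j,\varphi).
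\]
We take $\varphi=z^{j+1}$, and evaluate $(\nabla\zeta,\nabla z^{j+1})$ by \eqref{z} and \eqref{mass}:
\begin{equation}\label{low}
\tfrac12d_\tau\|\nabla z^j\|_\Omega^2+c\vartheta\|\zeta\|_\Omega^2-(\chi_h^{j+1}-\chi^{j+1},\zeta)\le\mathcal D^j(z^{j+1})+C\tau^2 .
\end{equation}

\medskip
\emph{Step II: The defect in the swept volume.}

The intermediate surfaces are regular. Hence, for $0\le\sigma\le\tau$ and continuous, piecewise smooth $\varphi$,
\begin{equation}\label{shift}
\|\varphi(\cdot+\sigma V)\|\le C\tn\varphi,\qquad\|\varphi(\cdot+\sigma V)-\varphi\|\le C\tau\|V\|_\infty\tn{\nabla\varphi}.
\end{equation}
The transport formula reads
\[
(d_\tau\chi_h^j,\varphi)=\frac1\tau\int_0^\tau\ip{V\cdot\nu_\sigma,\varphi(\cdot+\sigma V)}\d\sigma .
\]
Here $\nu_\sigma$ is the normal of the intermediate surface multiplied by the area element, and $|\nu_\sigma-\nu|\le C\tau|\nabla_hV|$. By (P3) and \eqref{shift},
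\[
|\mathcal D^j(\varphi)|\le C\|V\|_\infty\big(\eps+\tau\|\nabla_hV\|\big)\|\nabla\varphi\|_\Omega+C\tau\|V\|_\infty\|V\|\,\tn{\nabla\varphi}.
\]
By \eqref{WL2} and \eqref{sums}, $\|W\|\la1$. So $\tau\|V\|_\infty\|V\|\le C\tau+O^*(\tau^{1/2}S_j)$, which is an $\iota_j$. The coefficient of $\|\nabla\varphi\|_\Omega$ is at most $C(\eps_j+\alpha_j)$, where
\begin{equation}\label{alpha}
\alpha_j=\eps_j\|W\|_\infty+\ell D_j^2,\qquad\sum_{j\le m}\tau\alpha_j\la\tau^{5/4}.
\end{equation}

By \eqref{sliver} and \eqref{mass}, the right-hand side of \eqref{z} at level $j+1$ is at most
\[
C(\vartheta\|\zeta\|_\Omega+\eps_{j+1})(\|\varphi\|_\Omega+\tn\varphi).
\]
We take $\varphi=z^{j+1}_{(i)}$, use both lines of \eqref{dyadic}, and sum over $i$. This gives
\[
\tn{\nabla z^{j+1}}\le C\ell(\vartheta\|\zeta\|_\Omega+\eps_{j+1}).
\]
Consequently, for every $\delta>0$,
\begin{equation}\label{defect}
\sum\tau\mathcal D^j(z^{j+1})\le\delta\Big(\E_{n+1}^2+\vartheta\sum\tau\|\zeta\|_\Omega^2\Big)+C_\delta\Big(\ell^2\tau^2+\sum\tau\|\nabla z^{j+1}\|_\Omega^2\Big)+C\tau\max_{j\le m+1}\|\nabla z^j\|_\Omega .
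\end{equation}

\medskip
\emph{Step III: Coercivity from the Gibbs--Thomson law.}

We pull \eqref{sliver} back from $\Gamma_h^{j+1}$ to $\Gamma_h^j$. With $x^+=x+\tau V(x)$,
\[
(\chi_h^{j+1}-\chi^{j+1},\zeta)=\int_{\Gamma_h^j}\int_0^{\rho^+(x)}\zeta\big(x^+-\sigma\xi(t_{j+1},x^+)\big)\,J\d\sigma\d x .
\]
By \eqref{metric} and \eqref{Qnew}, $|J-1|\la\eps_{j+1}+\tau^{1/4}S_j$. We compare this integral with $\ip{\rho^+,\zeta}$ through three replacements.
\begin{enumerate}[label=(\roman*)]
\item Replacing $J$ by $1$ costs $\iota_j\|\rho^+\|$, because $\tn\zeta\la\tau^{1/4}$ by \eqref{zeta}.
\item Next we replace the integrand by $\zeta(x^+)$. By the Cauchy--Schwarz inequality along each normal and (P1), this costs
\[
C\|\rho^+\|_{L^3}^{3/2}\|\nabla\zeta\|_\Omega\le C\|\rho^+\|\,\eps_{j+1}^{1/2}\|\nabla\zeta\|_\Omega .
\]
\item Replacing $\zeta(x^+)$ by $\zeta(x)$ costs $C\|\rho^+\|\,w^{1/2}\|\nabla\zeta\|_\Omega$, where $w=\tau(1+\|W\|_\infty)$. To see this, let $\zeta_w$ be the mollification of $\zeta$ at scale $w$. By \eqref{trace}, $\tn{\zeta-\zeta_w}+w\tn{\nabla\zeta_w}\le Cw^{1/2}\|\nabla\zeta\|_\Omega$. Now apply the first bound in \eqref{shift} to $\zeta-\zeta_w$ and the second to $\zeta_w$.
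\end{enumerate}
By \eqref{small}, \eqref{e}, \eqref{sums} and \eqref{zeta},
\[
\sum_{j\le m}\tau\big(\eps_{j+1}D_j^2+\tau\|W\|_\infty\|\nabla\zeta\|_\Omega^2\big)\la\tau^{9/4}.
\]
Also $\eps_{j+1}^{1/2}\Theta_j\le\eps_{j+1}+\Theta_j^2$. The total cost is therefore at most $C\|\rho^+\|(\iota_j+\eps_{j+1}+\Theta_j^2)$. The term $\Theta_j^2$ is the reason for the exponent $4$ in Lemma \ref{lem:bulk}.

By \eqref{diff} and \eqref{zeta}, $|\ip{\rho^+-\rho_h,\zeta}|\la\tau^{3/2}S_j$, which is of the form $\tau\iota_j$. We take $\psi=\rho_h$ in \eqref{E2} and \eqref{nor}, and use \eqref{ubar}:
\[
-\ip{\rho_h,\zeta}\ge\beta\ip{W_\omega,\rho_h}_h+\|\nabla_h\rho_h\|^2-C\eps_j\|\rho_h\|-\iota_j\|\rho_h\|_1 .
\]
Since $\|\rho_h-\rho^+\|_1\le C\tau$, these estimates combine to
\[
-(\chi_h^{j+1}-\chi^{j+1},\zeta)\ge\beta\ip{W_\omega,\rho_h}_h+c\eps_{j+1}^2-C(\|\rho^+\|+\tau)(\eps_j+\eps_{j+1}+\Theta_j^2)-\iota_j^2 .
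\]
Young's inequality and Lemma \ref{lem:bulk} then give
\begin{equation}\label{coerc}
-\sum\tau(\chi_h^{j+1}-\chi^{j+1},\zeta)\ge\beta\sum\tau\ip{W_\omega,\rho_h}_h+c\E_{n+1}^2-C\sum\tau\|\rho^+\|^2-C\tau^2 .
\end{equation}

The kinetic term telescopes. Let $\mu_j=|\rho^j|_h$, computed on $\Gamma_h^j$, and $\mu=\max_{j\le m+1}\mu_j$. At the vertices, $\tau W_\perp=\rho_h-\rho$ and $\rho_h=\rho^+-r$. By \eqref{metric},
\[
2\tau\ip{W_\perp,\rho_h}_h\ge|\rho_h|_h^2-\mu_j^2\ge\mu_{j+1}^2-\mu_j^2-\big(C\tau+O^*(\Lambda_j)\big)\mu_{j+1}^2-C\mu\|[r]\| .
\]
Furthermore $\mu_{j+1}\le C(\|\rho^+\|+\tau)$ and $|\ip{W_\omega-W_\perp,\rho_h}_h|\le C\alpha_j(\mu+\tau)$. By \eqref{sums}, \eqref{r} and \eqref{alpha},
\begin{equation}\label{kin}
\sum\tau\ip{W_\omega,\rho_h}_h\ge\tfrac12\mu_{n+1}^2-C\sum\tau\|\rho^+\|^2-C\tau^2-C\tau\mu-\tau^{1/5}\mu^2 .
\end{equation}

\medskip
\emph{Step IV: Absorbing the lower-order term.}

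Let $\Phi$ and $\varphi$ be given by \eqref{ext} on $\Gamma_h^{j+1}$, with $f=\rho^{j+1}$ and a small fixed width $w$. By \eqref{sliver},
\[
c\|\rho^+\|^2\le(\chi_h^{j+1}-\chi^{j+1},\Phi).
\]
We write $\Phi=(\Phi-\varphi)+\varphi$. The first part is estimated by \eqref{sliver}, and the second by \eqref{z} and \eqref{mass}. This gives
\[
\|\rho^+\|^2\le C\eps_{j+1}\Big(w^{-1/2}k^{1/2}\eps_{j+1}+w^{1/2}\vartheta(\|\zeta\|_\Omega+\tau)+w^{-1/2}\|\nabla z^{j+1}\|_\Omega\Big).
\]
Given $\delta>0$, we choose first $w$ and then $\tau_0$ small, and obtain
\begin{equation}\label{absorb}
\|\rho^+\|^2\le\delta\big(\eps_{j+1}^2+\vartheta\|\zeta\|_\Omega^2\big)+C_\delta\|\nabla z^{j+1}\|_\Omega^2 .
\end{equation}

Let $\mathcal M=\max_{j\le m+1}\|\nabla z^j\|_\Omega+\beta^{1/2}\mu$. We sum \eqref{low}, insert \eqref{defect}--\eqref{absorb}, and fix $\delta$ small. For every $n\le m$,
\[
\|\nabla z^{n+1}\|_\Omega^2+\beta\mu_{n+1}^2+\E_{n+1}^2+\vartheta\sum\tau\|\zeta\|_\Omega^2\le C\sum\tau\|\nabla z^{j+1}\|_\Omega^2+C\big(\ell^2\tau^2+\tau\mathcal M+\tau^{1/5}\mathcal M^2\big).
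\]
The discrete Gronwall inequality removes the sum on the right. Taking the maximum over $n$ and absorbing the terms with $\mathcal M$, we arrive at
\[
\mathcal M^2+\E_{m+1}^2+\vartheta\sum_{j\le m}\tau\|\zeta\|_\Omega^2\le C\ell^2\tau^2 .
\]
By \eqref{ubar}, this proves Lemma \ref{lem:core}. \hfill$\square$

\end{document}
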